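\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand\Pic{\operatorname{Pic}}
\newcommand\Bun{\operatorname{Bun}}
\newcommand\Coh{\operatorname{Coh}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\End{\operatorname{End}}
\newcommand\ev{\operatorname{ev}}
\newcommand\ch{\operatorname{ch}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\sm{\mathrm{sm}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
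\title[Generic injectivity of the theta map]{Rank-level duality and the generic injectivity of the theta map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H60, Secondary 14K25, 14C22}

\begin{abstract}
A line bundle on a curve is determined by its theta divisor. For bundles of rank $r$, rank-level duality identifies the map sending a bundle to its theta divisor with the map defined by the level one conformal blocks of $\mathfrak{sl}(r)$. A. Beauville conjectured that in genus at least three this map is generically injective, except on hyperelliptic curves, where it should have degree two. We prove this conjecture for every complex curve of genus at least three and every rank. We also show that on these curves the maps of all higher levels are birational onto their images.
\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g$, and let $J=\Pic^{g-1}(C)$, with its theta divisor $\Theta$. For a line bundle $N$ of degree zero, the set of $L\in J$ with $H^0(C,N\otimes L)\neq 0$ is a translate of $\Theta$. It determines $N$, because $\Theta$ is a principal polarization. The same recipe applies to a vector bundle $E$ of rank $r$ with trivial determinant. The locus
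$$\Theta_E=\{L\in J \mid H^0(C,E\otimes L)\neq 0\}$$
is either all of $J$ or, in a natural way, a divisor in $|r\Theta|$. One would like to know whether $\Theta_E$ still determines $E$.

Rank-level duality explains why this question is basic. Let $M$ be the moduli space of semistable bundles of rank $r$ with trivial determinant, and let $\cL$ be the ample generator of $\Pic(M)$. Then $H^0(M,\cL^k)$ is the space of conformal blocks of $\mathfrak{sl}(r)$ at level $k$ (see \cite{BL}). We write $\varphi_k$ for the rational map that it defines on $M$. The tensor product of bundles pairs rank $r$ at level $k$ with rank $k$ at level $r$, and this pairing is perfect (see \cite{NT} in genus zero and \cite{Bel1,Bel2,MO} in general). The case $k=1$, due to A. Beauville, M. S. Narasimhan and S. Ramanan \cite{BNR}, is an isomorphism
\begin{equation}\label{bnr}
H^0(M,\cL)^*\simeq H^0(J,\cO(r\Theta)).
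\end{equation}
It identifies $\varphi_1$ with the \emph{theta map} $E\mapsto\Theta_E$.

In \cite[Section 6]{Be3}, Beauville conjectured that for $g\geq 3$ the theta map is generically injective if $C$ is not hyperelliptic, and generically two-to-one onto its image if $C$ is hyperelliptic. He had proved this for $r=2$ in \cite{Be1}; see \cite{BV1,GI} for finer results in that rank. For $r\geq3$, S. Brivio and A. Verra \cite{BV2} proved generic injectivity when $C$ is general and $g\geq\binom{3r}{r}-2r-1$. G. H. Hitching and M. Hoff \cite{HH} lowered the bound to about $(2r+2)(2r+1)$, for Petri general curves. To our knowledge the conjecture was open for special curves, and for every fixed genus once the rank is large.

From now on $g\geq 3$ and $r\geq 2$. If $C$ is hyperelliptic, $\iota$ denotes its hyperelliptic involution. We prove the conjecture in full.

\begin{theorem}\label{main}
Let $E$ be a general point of $M$, and let $E'$ be any semistable bundle of rank $r$ with trivial determinant.
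\begin{enumerate}
\item If $C$ is not hyperelliptic, then $\Theta_{E'}=\Theta_E$ if and only if $E'\simeq E$. Hence $\varphi_1$ is birational onto its image.
\item If $C$ is hyperelliptic, then $\Theta_{E'}=\Theta_E$ if and only if $E'\simeq E$ or $E'\simeq\iota^*E^*$. These two bundles are not isomorphic. Hence $\varphi_1$ has degree two onto its image.
\end{enumerate}
\end{theorem}

The hyperelliptic exception disappears at the next level.

\begin{theorem}\label{higher}
For every curve of genus $g\geq3$, every $r\geq 2$ and every $k\geq 2$, the map $\varphi_k$ is birational onto its image.
\end{theorem}

\begin{remark}
The assumption $g\geq3$ cannot be dropped from Theorem \ref{main}: for $g=2$ and $r=4$ the theta map has degree $30$ (see \cite{Pau}). Both theorems concern a general $E$, and for $g\geq 4$ Definition \ref{good} gives explicit conditions on $E$ that suffice for Theorem \ref{main}. Separation of all points of $M$ is a different problem, studied in \cite{EP} at levels quadratic in $r$.
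\end{remark}

Parts of our argument resemble S. Mukhopadhyay's work \cite{Muk} on odd orthogonal Lie algebras, which in turn follows \cite{A,NT}. There, a single level one section for a tensor product gives a pairing between two theories. One transports the question along a flat family, examines it near a degenerate member, and finishes with a computation on the smallest building blocks. We work with the pairing between $\operatorname{SL}_r$ and $\operatorname{GL}_k$. Here the curve stays fixed, and it is the theta divisor or the auxiliary bundle that degenerates. No theorem of \cite{Muk} is needed as an input. The argument has four steps.

\subsubsection{Passage to the dual side} By \eqref{bnr}, a question about rank $r$ at level one becomes a question about divisors in $J$. The divisor $\Theta_E$ carries a sheaf $\cF_E$ of rank one, from which $E$ is recovered by the Fourier--Mukai transform \cite{Mukai}. Two bundles with the same theta divisor thus give two divisor classes on one variety.

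\subsubsection{The class group} For $g\geq4$, we show that the class group of a general $\Theta_E$ is generated by $\Pic(J)$ and $\cF_E$. This uses the ampleness of Picard bundles, as in W. Fulton and R. Lazarsfeld \cite{FL}. A Riemann--Roch computation then leaves only $\cF_E$ and its dual, and the dual can come from a bundle on $C$ only if $C$ is hyperelliptic. The model for this step is the theory of determinantal hypersurfaces in projective space, where the two sheaves correspond to a matrix and its transpose (see \cite{Be2,RV}).

\subsubsection{Degeneration to a nodal surface} For $g=3$ the divisor $\Theta_E$ is a surface, and we need a Noether--Lefschetz theorem inside the family of theta divisors. We prove it by Lefschetz's monodromy method. The conormal directions of the discriminant are nilpotent Higgs fields, as in G. Laumon's work \cite{Lau}. From this we deduce that the discriminant is irreducible in codimension one and that its general member has a single node.

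\subsubsection{The minimal case at higher level} For Theorem \ref{higher}, we degenerate a bundle of rank two to a sum of line bundles. The pairing vanishes to second order in the smoothing parameter, and its leading coefficient determines $\cF_E$. This expansion takes the place of the sewing formula in \cite[Section 4]{Muk}.

\medskip
The dimension counts used along the way are collected in Section \ref{keylemmas}.

\section{Basic definitions}\label{basic}

Let $K$ be the canonical bundle of $C$ and $\vartheta\in H^2(J,\ZZ)$ the class of $\Theta$. Fix $x_0\in C$ and a Poincar\'e bundle $\cP$ on $C\times J$ which is trivial on $\{x_0\}\times J$. For $x\in C$, the restriction $\cP_x$ of $\cP$ to $\{x\}\times J$ lies in $\widehat J=\Pic^0(J)$. We write $p$ for any projection with fibre $C$, and we omit pull-backs from the notation.

A property holds for a \emph{general} bundle if it holds on a dense open substack of the stack $\Bun_{n,d}$ of bundles of rank $n$ and degree $d$. The properties that we establish in this sense are invariant under twisting by $\Pic^0(C)$. They therefore hold also for a general bundle with prescribed determinant.

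\subsection{Line subsheaves}
Let $V$ be a bundle of rank $n$ and degree $d$. For a reduced divisor $Z$ of large degree, the complex $Rp_*(V\otimes\cP)$ is represented, compatibly with base change, by the map of vector bundles
\begin{equation}\label{complex}
\ev:\ \cA=p_*(V(Z)\otimes\cP)\longrightarrow \cB=p_*\big((V(Z)\otimes\cP)|_{Z\times J}\big)\simeq\bigoplus_{x\in Z}\cP_x^{\oplus n}.
\end{equation}
Here $\operatorname{rk}\cA-\operatorname{rk}\cB=d$.

Let $Q(V)$ be the Quot scheme of subsheaves $A\subset V$ such that $A$ is a line bundle of degree $1-g$. Writing $A=L^{-1}$, its points are the pairs $(L,[s])$ with $L\in J$ and $0\neq s\in H^0(V\otimes L)$. If $P\to J$ is the bundle of lines in $\cA$, then $Q(V)\subset P$ is the zero scheme of the composite $\cO_P(-1)\to\cA\to\cB$. Its expected dimension is $g-1+d$. We denote by $\cK_V$ the restriction of $\cO_P(-1)$ to $Q(V)$.

\subsection{The theta sheaf}\label{sheaf}
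Let $E$ be a bundle of degree zero. We say that $E$ \emph{has a theta divisor} if $\det(\ev)$ is not identically zero. In that case $D=\Theta_E$ is the divisor of $\det(\ev)$, and we put
$$\cF_E=\operatorname{coker}(\ev)=R^1p_*(E\otimes\cP),\qquad \cF_E^\vee=\operatorname{coker}(\ev^*)=\mathcal{E}xt^1(\cF_E,\cO_J).$$
Both sheaves are Cohen--Macaulay $\cO_D$-modules with support $D$, and both have $D$ as their Fitting divisor.

At a point of the smooth locus $D_\sm$, the map $\ev$ has corank one, since the multiplicity of the determinant is at least the corank. Wherever it has corank one, $\ev$ is locally of the form $\operatorname{diag}(1,\dots,1,f)$, and $Q(E)\to D$ is an isomorphism. Thus $\cK_E$ and $\cF_E$ restrict to line bundles on $D_\sm$. Taking determinants in $0\to\cK_E\to\cA\to\cB\to\cF_E\to0$ gives
\begin{equation}\label{kf}
\cF_E\simeq\cK_E(D),\qquad \cF_E^\vee\simeq\cK_E^{-1}\simeq\cF_E^{-1}(D)\qquad\text{on } D_\sm .
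\end{equation}
If $D$ is normal, then $\cF_E$ and $\cF_E^\vee$ are reflexive, and so they are determined by their restrictions to $D_\sm$.

\subsection{The rank-level pairing}\label{pairing}
Let $F$ be a bundle of rank $k$ and degree $k(g-1)$. By \cite{DN}, the determinant of the cohomology of $E\otimes F$, as $E$ varies, defines a section $\theta_F\in H^0(M,\cL^k)$, up to a scalar. This construction works in families. If $F_u$ is parametrized by a smooth curve, then locally on that curve $u\mapsto\theta_{F_u}$ is a regular map to $H^0(M,\cL^k)$. Up to a unit, $\theta_{F_u}(E)$ is the determinant of a two-term complex computing $R\Gamma(C,E\otimes F_u)$.

For $k=1$ we use the theorem of \cite{BNR} in the following form: $\varphi_1$ is defined exactly at the bundles having a theta divisor, and $\varphi_1(E)=\varphi_1(E')$ if and only if $\Theta_E=\Theta_{E'}$ as divisors.

\section{Recovering a bundle from its theta sheaf}

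In this section we show that $\cF_E$ remembers $E$, and we determine when $\cF_E^\vee$ is again a theta sheaf.

\begin{proposition}\label{fm}
Let $E$ and $E'$ be bundles of degree zero having theta divisors, and let $\alpha\in\widehat J$.
\begin{enumerate}
\item If $\cF_{E'}\simeq\cF_E\otimes\alpha$, then $E'\simeq E$.
\item If $\cF_{E'}\simeq\cF_E^\vee\otimes\alpha$, then $C$ is hyperelliptic and $E'\simeq\iota^*E^*$.
\item If $C$ is hyperelliptic, then $\cF_{\iota^*E^*}\simeq\cF_E^\vee\otimes\beta$ for some $\beta\in\widehat J$. In particular $\Theta_{\iota^*E^*}=\Theta_E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $L_0\in J$. Let $\mathcal N$ be the Poincar\'e bundle on $\widehat J\times J$ which is trivial on $\widehat J\times\{L_0\}$. By \cite[Theorem 2.2]{Mukai}, the functor $\Phi(G)=R\operatorname{pr}_{J*}(G\otimes\mathcal N)[1]$ is an equivalence $D^b(\widehat J)\to D^b(J)$.

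The map $a:C\to\widehat J$, $x\mapsto\cP_x$, is an Abel--Jacobi embedding, and $(a\times1)^*\mathcal N\simeq\cP\otimes L_0^{-1}$. We have $\cF_E=Rp_*(E\otimes\cP)[1]$. Relative Serre duality gives $\cF_E^\vee=Rp_*(E^*\otimes K\otimes\cP^{-1})[1]$. Therefore
\begin{align}
\cF_E\otimes\alpha&\simeq\Phi\big((\alpha+a)_*(E\otimes L_0)\big),\label{fm1}\\
\cF_E^\vee\otimes\alpha&\simeq\Phi\big((\alpha-a)_*(E^*\otimes K\otimes L_0^{-1})\big).\label{fm2}
\end{align}

In case (1), we get $a_*(E'\otimes L_0)\simeq(\alpha+a)_*(E\otimes L_0)$. Comparing supports, translation by $\alpha$ preserves $a(C)$. It induces an automorphism of $C$ acting trivially on $H^0(K)$, and this must be the identity. So $\alpha=0$ and $E'\simeq E$.

In case (2), comparing supports gives $\alpha-a=a\circ\tau$ for an automorphism $\tau$ of $C$ acting as $-1$ on $H^0(K)$. The canonical map is $\tau$-invariant and $\tau\neq1$. So $C$ is hyperelliptic and $\tau=\iota$. Since $\iota^*(K\otimes L_0^{-1})\simeq L_0$, we get $E'\simeq\iota^*E^*$.

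For (3), the map $a+a\circ\iota$ is constant, with value $\beta$ say. Now compare \eqref{fm1} for $\iota^*E^*$ and $\alpha=0$ with \eqref{fm2} for $E$ and $\alpha=\beta$.
\end{proof}

\section{Divisor classes on a theta divisor}

\subsection{A Lefschetz theorem}
We use Sommese's theorem in the following form \cite[Theorem 7.1.1]{Laz}. Let $Y$ be the zero locus of a section of an ample bundle of rank $e$ on a smooth projective variety $X$. Then $H^i(X,\ZZ)\to H^i(Y,\ZZ)$ is bijective for $i<\dim X-e$ and injective for $i=\dim X-e$.

\begin{proposition}\label{lef}
Let $V$ be a bundle of degree $d$ with $m=g-1+d\geq1$. Assume that $Q(V)$ is smooth of dimension $m$ at each of its points. Then $Q(V)$ is non-empty and connected. If $m\geq3$, then $\Pic(Q(V))$ and $H^2(Q(V),\ZZ)$ are generated by $\cK_V$ and by classes pulled back from $J$.
\end{proposition}

\begin{proof}
Embed $V$ as a subbundle of $N^{\oplus q}$, for a line bundle $N$ of large degree. This makes $\cA$ a subbundle of $p_*(N(Z)\otimes\cP)^{\oplus q}$. The dual of the Picard bundle $p_*(N(Z)\otimes\cP)$ is ample \cite[Chapter VII, Section 2]{ACGH}. Hence $\cA^*$ is ample, which means that $\cO_P(1)$ is ample.

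By \eqref{complex}, $\cB$ is a sum of numerically trivial line bundles. So $\cB\otimes\cO_P(1)$ is ample, and $\dim P-\operatorname{rk}\cB=m$. Sommese's theorem for $H^0$ gives the first assertion. If $m\geq3$, restriction from $P$ to $Q(V)$ is an isomorphism of integral Hodge structures on $H^1$ and $H^2$. By the exponential sequence it is an isomorphism on Picard groups. Finally, $P$ is a projective bundle over $J$.
\end{proof}

\begin{definition}\label{good}
A bundle $E$ of rank $r$ and degree zero is called \emph{good} if
\begin{enumerate}
\item $Q(E)$ is smooth of dimension $g-1$ at each of its points;
\item the locus $\{L\in J\mid h^0(E\otimes L)\geq2\}$ has dimension at most $g-4$. For $g=3$ this means that it is empty.
\end{enumerate}
\end{definition}

A general bundle is good, by Lemmas \ref{smooth} and \ref{pencil}.

\begin{proposition}\label{class}
A good bundle $E$ has a theta divisor $D$. It is irreducible and normal, and $\dim(D\setminus D_\sm)\leq g-4$. If $g\geq4$, then $\Pic(D_\sm)$ is generated by $\Pic(J)$ and $\cF_E$.
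\end{proposition}

\begin{proof}
By Proposition \ref{lef}, $Q(E)$ is irreducible of dimension $g-1$. Its image in $J$ is the support of $\Theta_E$, so $E$ has an irreducible theta divisor. By Section \ref{sheaf}, $D$ is isomorphic to $Q(E)$ over the locus where $h^0(E\otimes L)=1$, and so it is smooth there. This gives the bound on the singular locus. A hypersurface which is smooth in codimension one is normal.

Since $D_\sm$ is an open subset of the smooth variety $Q(E)$, the map $\Pic(Q(E))\to\Pic(D_\sm)$ is surjective. The last assertion follows from Proposition \ref{lef} and \eqref{kf}.
\end{proof}

\subsection{A numerical invariant}\label{numerical}
Let $E$ be good and $D=\Theta_E$. Let $T\subset J$ be the intersection of $g-3$ general members of $|3\Theta|$; thus $T=J$ if $g=3$. By Proposition \ref{class} and Bertini's theorem, $S=D\cap T$ is a smooth projective surface contained in $D_\sm$. Let $\xi\in H^2(S,\QQ)$ be the class of $D|_S$.

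For any bundle $E'$ of rank $r$ and degree zero with $\Theta_{E'}=D$, we define
$$\eta_{E'}=c_1(\cF_{E'}|_S)-\tfrac12\xi\ \in H^2(S,\QQ).$$
We do not assume that $E'$ is good. By \eqref{kf}, replacing $\cF_{E'}$ by $\cF_{E'}^\vee$ in this formula changes the sign of the class.

\begin{proposition}\label{eta}
The class $\eta_{E'}$ is orthogonal to the image of $H^2(J,\QQ)$, and
$$\eta_{E'}^2=-\tfrac1{12}\xi^2<0.$$
If $\nu\in H^2(J,\QQ)$ and $\nu|_S$ is orthogonal to the image of $H^2(J,\QQ)$, then $\nu=0$.
\end{proposition}

\begin{proof}
The Grothendieck--Riemann--Roch theorem for $p$ gives
$$\ch Rp_*(E'\otimes\cP)=r\ch Rp_*\cP=-r\vartheta.$$
So $\ch(\cF_{E'})=r\vartheta=[D]$, with no terms of higher degree.

The resolution $\cA\to\cB$ of $\cF_{E'}$ stays exact on $T$. Let $i:S\to T$ be the inclusion, and put $\eta=\eta_{E'}$. Grothendieck--Riemann--Roch for $i$ gives
$$[S]=i_*\Big(e^{\eta+\xi/2}\,\frac{1-e^{-\xi}}{\xi}\Big)=i_*\Big(1+\eta+\frac{\eta^2}{2}+\frac{\xi^2}{24}\Big).$$
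In degree four this says $i_*\eta=0$, which gives the orthogonality. In degree six it gives the value of $\eta^2$.

The class of $S$ in $J$ is a positive multiple of $\vartheta^{g-2}$. The last assertion is therefore the hard Lefschetz theorem for $J$.
\end{proof}

\section{Degeneration in genus three}

Throughout this section $g=3$ and $r\geq3$. Our aim is the following substitute for the last part of Proposition \ref{class}. ``Very general'' means outside a countable union of proper analytic subsets.

\begin{proposition}\label{nl}
For a very general $E\in M$, every divisor class in $H^2(\Theta_E,\QQ)$ lies in the span of $H^2(J,\QQ)$ and $c_1(\cF_E)$.
\end{proposition}

\subsection{The family of surfaces}
Let $B\subset M$ be the stable locus. It is smooth, and it is simply connected by \cite{DU}. A universal bundle exists \'etale locally on $B$, and it is unique up to line bundles from the base. So the schemes $Q(E)$ form a proper family $\pi:\cQ\to B$.

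At a point $(E,A)$ of $\cQ$, the obstruction to deforming $A$ along with $E$ is given by the natural map
$$T_EB=H^1(\End_0E)\longrightarrow\Ext^1(A,E/A).$$
Its Serre dual sends $t\in\Hom(E/A,A\otimes K)$ to the nilpotent Higgs field
$$\phi_t:\ E\to E/A\xrightarrow{\ t\ }A\otimes K\to E\otimes K .$$
The map $t\mapsto\phi_t$ is injective, so the obstruction map is surjective. It follows that $\cQ$ is smooth of dimension $\dim B+\chi(A,E/A)=\dim B+2$, and that
$$\operatorname{coker}(d\pi)=R^1p_*\mathcal{H}om(A,E/A).$$

Let $\Sigma$ be the scheme of rank one quotients of this sheaf. By relative Serre duality, $\Sigma$ represents the triples $(E,A,[t])$ with $t\neq0$. For such a triple, the covector $\phi_t\in T_E^*B$ annihilates the image of $d\pi$. The image of $\Sigma$ in $B$ is the set of critical values of $\pi$. We denote its complement by $U$. By Lemma \ref{smooth}, $U$ is not empty.

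\subsection{The general singular member}
Let $\Sigma_0\subset\Sigma$ be the open subscheme on which $A$ is a subbundle and $t$ is surjective. Let $\Delta\subset B$ be the closure of its image.

\begin{proposition}\label{node}
The complement of $U$ is the union of $\Delta$ and a closed set of codimension at least two. If $\Delta$ is a divisor, then it is irreducible, and for a general $E\in\Delta$ the surface $Q(E)$ has exactly one singular point, which is an ordinary node.
\end{proposition}

\begin{proof}
By Lemma \ref{flags}, the image of $\Sigma\setminus\Sigma_0$ has codimension at least two, and $\Sigma_0$ is either empty or smooth and irreducible of dimension $\dim B-1$. This gives the first assertion and the irreducibility.

Suppose that $\Delta$ is a divisor. By generic smoothness, a general $E\in\Delta$ is a smooth point of $\Delta$, every point of $\Sigma$ above $E$ lies in $\Sigma_0$, and $\Sigma_0\to\Delta$ is \'etale at these points. Let $(E,A,[t])$ be one of them. The image of $d\pi$ at $(E,A)$ contains $T_E\Delta$, so $\phi_t$ spans the conormal line of $\Delta$ at $E$. But $\phi_t$ has image $A\otimes K$, and so it determines $A$ and $t$. Hence $\Sigma$ has only one point above $E$. Thus $\pi$ has exactly one critical point on $Q(E)$, and $d\pi$ has corank one there.

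In suitable local analytic coordinates we can now write
$$\pi(x,y,b)=(b,f(x,y,b)),\qquad b\in\mathbb{C}^{\dim B-1}.$$
Then $\operatorname{coker}(d\pi)=\cO/(f_x,f_y)$, and $\Sigma$ is the scheme $f_x=f_y=0$. A vector in the kernel of the Hessian of $f$ in $(x,y)$ is tangent to $\Sigma$ and is killed by $d\pi$. Since $\Sigma\to B$ is unramified at our point, such a vector is zero. So the Hessian is non-degenerate.
\end{proof}

\subsection{Invariant classes}
For $E\in U$, let $I_E\subset H^2(Q(E),\QQ)$ be the span of $H^2(J,\QQ)$ and $c_1(\cK_E)$. These classes are flat and invariant under the monodromy of $\pi$ over $U$.

\begin{proposition}\label{invariant}
The space of monodromy invariants in $H^2(Q(E),\QQ)$ is $I_E$.
\end{proposition}

\begin{proof}
It is enough to prove this at one point of $U$. Choose a general pair consisting of a bundle $G$ of rank $r$ with determinant $\cO(x_0)$ and a surjection $\rho:G_{x_0}\to\mathbb C^2$. Let $G'\subset G$ be the kernel of $G\to\mathbb C^2$. The bundles $E_u$ with $G'\subsetneq E_u\subsetneq G$ are parametrized by $u\in\mathbb P^1$, and they have trivial determinant.

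The pairs $(G,\rho)$ form an irreducible stack. Every bundle with determinant $\cO(-x_0)$ occurs as some $G'$, and every bundle with trivial determinant occurs as some $E_u$. So $G$ and $G'$ are general, and $E_u\in U$ for general $u$. By Lemma \ref{smooth} and Proposition \ref{lef}, $Y=Q(G)$ is a smooth threefold, $\Gamma=Q(G')$ is a smooth connected curve, and $H^2(Y,\QQ)$ is spanned by $H^2(J,\QQ)$ and $c_1(\cK_G)$.

The two components of $s\mapsto\rho(s(x_0))$ are sections of $\cK_G^{-1}$ on $Y$. They span a pencil whose members are the surfaces $Q(E_u)$ and whose base scheme is $\Gamma$. The blow-up $\widetilde Y$ of $Y$ along $\Gamma$ is therefore a smooth projective model of the family $Q(E_u)$.

An invariant class is in particular invariant along this pencil. By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Del}, it is the restriction of a class on $\widetilde Y$. Now $H^2(\widetilde Y,\QQ)$ is spanned by $H^2(Y,\QQ)$ and the exceptional divisor. The latter cuts out $\Gamma$ on $Q(E_u)$, and $\Gamma$ has class $-c_1(\cK_{E_u})$ there.
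\end{proof}

\subsection{Proof of Proposition \ref{nl}}
Let $\mathbb T$ be the local system on $U$ formed by the rational classes in $H^2(Q(E))$ all of whose parallel transports have type $(1,1)$. Hodge loci are analytic. So for a very general $E$, the fibre $\mathbb T_E$ contains all divisor classes. Fix such an $E$, which we may assume to be good. Then $Q(E)=\Theta_E=D$ is a smooth surface in $J$. By \eqref{kf}, it suffices to show that $\mathbb T_E\subset I_E$.

Since $B$ is simply connected, Proposition \ref{node} shows that $\pi_1(U)$ is normally generated by one loop around $\Delta$, and is trivial if $\Delta$ is not a divisor. By the Picard--Lefschetz formula \cite[Chapter 3]{Voi}, this loop acts by
$$\gamma\longmapsto\gamma+(\gamma\cdot\delta)\,\delta,$$
where $\delta\in H^2(D,\QQ)$ is the vanishing cycle of the node. We put $\delta=0$ if $\Delta$ is not a divisor. Let $W$ be the span of the monodromy orbit of $\delta$. Then $W^\perp$ is the space of invariants, and so $W^\perp=I_E$ by Proposition \ref{invariant}.

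We claim that $\delta\notin\mathbb T_E$. Otherwise $W\subset\mathbb T_E$ consists of classes of type $(1,1)$, and $H^{2,0}(D)\subset I_E\otimes\mathbb C$. This would give $h^{2,0}(D)\leq h^{2,0}(J)=3$. However, the sequence $0\to\cO_J\to\cO_J(D)\to K_D\to0$ gives $h^{2,0}(D)=r^3+2$. This proves the claim.

Let $\gamma\in\mathbb T_E$. As $\mathbb T_E$ is stable under monodromy, it contains $(\gamma\cdot\delta)\delta$, and so $\gamma\cdot\delta=0$. The same holds for every monodromy translate of $\gamma$. Hence $\gamma\in W^\perp=I_E$. \qed

\section{Proof of Theorem \ref{main}}

We first treat a single bundle, and then pass to the general one.

\begin{proposition}\label{single}
Let $E$ be good. If $g=3$, assume also that $E$ satisfies the conclusion of Proposition \ref{nl}. Let $E'$ be a bundle of rank $r$ and degree zero with $\Theta_{E'}=\Theta_E$. Then either $E'\simeq E$, or $C$ is hyperelliptic and $E'\simeq\iota^*E^*$.
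\end{proposition}

\begin{proof}
Put $D=\Theta_E$. Suppose first that $g\geq4$. By Proposition \ref{class}, there are $m\in\ZZ$ and $N\in\Pic(J)$ with
$$\cF_{E'}\simeq\cF_E^{\otimes m}\otimes N\qquad\text{on }D_\sm.$$
Restricting to the surface $S$ of Section \ref{numerical}, we get
\begin{equation}\label{relation}
\eta_{E'}=m\,\eta_E+\nu|_S,\qquad \nu=c_1(N)+\tfrac{m-1}{2}[D]\in H^2(J,\QQ).
\end{equation}
By Proposition \ref{eta}, both $\eta_E$ and $\eta_{E'}$ are orthogonal to $H^2(J,\QQ)$, and so $\nu=0$. They have the same non-zero square, and so $m=\pm1$.

If $m=1$, then $N\in\widehat J$. If $m=-1$, then $N\simeq\cO_J(D)\otimes\alpha$ with $\alpha\in\widehat J$. By \eqref{kf}, we have on $D_\sm$
\begin{equation}\label{two}
\cF_{E'}\simeq\cF_E\otimes\alpha\qquad\text{or}\qquad\cF_{E'}\simeq\cF_E^\vee\otimes\alpha,\qquad\text{with }\alpha\in\widehat J.
\end{equation}
The sheaves are reflexive on the normal variety $D$, so \eqref{two} holds on all of $D$.

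Now suppose that $g=3$, so that $D=S$ is smooth. By hypothesis, $\eta_{E'}=m\eta_E+\nu|_S$ for some $m\in\QQ$ and $\nu\in H^2(J,\QQ)$. As before, $\nu=0$ and $m=\pm1$. So $\cF_{E'}$ has the same rational first Chern class as $\cF_E$ or $\cF_E^\vee$. The Lefschetz hyperplane theorem gives $H_1(D,\ZZ)\simeq H_1(J,\ZZ)$. Hence $H^2(D,\ZZ)$ is torsion free and $\Pic^0(D)=\widehat J$, and \eqref{two} holds again.

In both cases we conclude by Proposition \ref{fm}.
\end{proof}

We can now finish the proof. The case $g=3$, $r=2$ is contained in the theorem of Beauville \cite{Be1}: for $r=2$ and $g\geq3$ the theta map is a finite morphism, of degree one onto its image if $C$ is not hyperelliptic and of degree two if it is. So assume that $g\geq4$ or $r\geq3$.

Consider the set of stable $E$ having a theta divisor for which the fibre of $\varphi_1$ through $E$ contains a point other than $E$ and, in the hyperelliptic case, $\iota^*E^*$. This set is constructible. By Propositions \ref{nl} and \ref{single}, it does not contain a very general point of $M$. So it is not dense, which proves the ``only if" statements.

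In every case with $C$ hyperelliptic, Proposition \ref{fm}(3) gives $\Theta_{\iota^*E^*}=\Theta_E$. For a good $E$ it also gives $\eta_{\iota^*E^*}=-\eta_E$. Since $\eta_E\neq0$, the bundles $E$ and $\iota^*E^*$ are not isomorphic. This completes the proof of Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{higher}}

\subsection{The minimal case}
Let $E$ be a bundle of degree zero with theta divisor $D$, and let $L_1,L_2\in D_\sm$. For $i=1,2$, choose generators
$$s_i\in\Hom(L_i^{-1},E),\qquad t_i\in\Hom(E,K\otimes L_i^{-1})=H^1(E\otimes L_i)^*$$
of these one-dimensional spaces. The composite $t_2s_1$ lies in $H^0(K\otimes L_1\otimes L_2^{-1})$, which is dual to $H^1(L_1^{-1}\otimes L_2)$. The same holds with the indices exchanged.

Let $a\in H^1(L_1^{-1}\otimes L_2)$ and $b\in H^1(L_2^{-1}\otimes L_1)$. Deformations of bundles on a curve are unobstructed. So there is a family $F_u$ over a smooth curve, with local parameter $u$, such that $F_0=L_1\oplus L_2$ and the Kodaira--Spencer class at $u=0$ is $a+b$.

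\begin{lemma}\label{leading}
Up to a unit, the determinant of $R\Gamma(C,E\otimes F_u)$ equals
$$u^2\,\langle a,t_2s_1\rangle\,\langle b,t_1s_2\rangle+O(u^3).$$
\end{lemma}

\begin{proof}
Near $u=0$, the complex is represented by a $2\times2$ matrix $H^0(E\otimes F_0)\to H^1(E\otimes F_0)$ which vanishes at $u=0$. Its derivative at $u=0$ is the cup product with the Kodaira--Spencer class. In the basis $s_1,s_2$ and the basis dual to $t_1,t_2$, this derivative has zero diagonal entries. Its off-diagonal entries are $\langle a,t_2s_1\rangle$ and $\langle b,t_1s_2\rangle$.
\end{proof}

\subsection{The general case}
Let $E\in M$ be general, and suppose that $\varphi_k(E')=\varphi_k(E)$ with $k\geq2$. We show that $E'\simeq E$. In characteristic zero this implies Theorem \ref{higher}.

Choose $\sigma\in H^0(M,\cL)$ with $\sigma(E)\neq0$. Then $\sigma(E')\neq0$ as well. Using the sections in $\sigma^{k-j}H^0(M,\cL^j)$, we find $\varphi_j(E')=\varphi_j(E)$ for $j=1,2$. In particular $E$ and $E'$ have the same theta divisor $D$, which is irreducible and normal. We write $s_i',t_i'$ for the generators attached to $E'$.

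Since $\varphi_2(E')=\varphi_2(E)$, Section \ref{pairing} shows that $\theta_{F_u}(E)$ and $\theta_{F_u}(E')$ vanish to the same order at $u=0$. By Lemma \ref{leading}, for all $a$ and $b$,
\begin{equation}\label{samezeros}
\langle a,t_2s_1\rangle\langle b,t_1s_2\rangle=0\iff\langle a,t_2's_1'\rangle\langle b,t_1's_2'\rangle=0.
\end{equation}

Fix a general $L_2\in D$. By Lemma \ref{kernel}, $t_2s_1$ vanishes for only finitely many $L_1\in D_\sm$. By symmetry, $t_1s_2\neq0$ for general $L_1$. It then follows from \eqref{samezeros} that, for general $L_1$, the section $t_2's_1'$ is a non-zero multiple of $t_2s_1$.

Remove from $D_\sm$ the point $L_2$ and the finitely many points where $t_2s_1=0$, and call the result $D_1$. On $D_1$, the spaces $H^0(K\otimes L_1\otimes L_2^{-1})$ form a vector bundle $\mathcal V=p_*(K\otimes L_2^{-1}\otimes\cP)$. Composition with $t_2$ and with $t_2'$ gives maps
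$$\mu:\cK_E\to\mathcal V,\qquad\mu':\cK_{E'}\to\mathcal V.$$
The map $\mu$ is the inclusion of a subbundle. The map $\mu'$ is non-zero and has the same image as $\mu$ at a general point. So $\mu'$ factors through $\mu$. Since $\dim D\geq2$, we obtain
$$\cK_{E'}\simeq\cK_E(-R)\qquad\text{on }D_\sm$$
for an effective divisor $R$.

Choose the surface $S$ of Section \ref{numerical} so that it meets $R$ properly. By \eqref{kf}, the class of $R|_S$ is $\eta_E-\eta_{E'}$. By Proposition \ref{eta}, this class has degree zero against the ample class $\xi$. As $S$ is cut out on $D$ by $g-3$ ample divisors, $R=0$.

Thus $\cF_{E'}\simeq\cF_E$ on $D_\sm$, and hence on $D$. Proposition \ref{fm}(1) gives $E'\simeq E$. \qed

\section{Key lemmas}\label{keylemmas}

All the dimension counts follow from one standard formula. The stack $\Coh_{n,d}$ of coherent sheaves on $C$ is smooth and irreducible of dimension $n^2(g-1)$. The stack of extensions $0\to G'\to V\to G''\to0$ is a vector bundle stack over the stack of pairs $(G',G'')$, of relative dimension $-\chi(G'',G')$; see \cite[Section 3]{GHS}. Here $\chi(G,G')=\dim\Hom(G,G')-\dim\Ext^1(G,G')$.

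Consider the stack of bundles $V$ with a filtration whose successive quotients $G_1,\dots,G_m$ have fixed ranks and degrees, $G_1$ being the subsheaf. By the above, it maps smoothly to the stack of tuples $(G_i)$, with irreducible fibres. Impose on $(G_i)$ a condition of codimension $c$. The resulting stack, if non-empty, has dimension
\begin{equation}\label{count}
\dim\Bun+\sum_{i<j}\chi(G_i,G_j)-c,
\end{equation}
where $\Bun$ is the stack of bundles with the rank and degree of $V$. The forgetful map to $\Bun$ is representable, so its image has at most this dimension.

\begin{lemma}\label{smooth}
For a general bundle $V$ of rank at least two and degree $d$, the scheme $Q(V)$ is smooth of dimension $g-1+d$ at each of its points.
\end{lemma}

\begin{proof}
We have $\chi(A,V/A)=\chi(A,V)-\chi(\cO_C)=d+g-1$. So the stack of pairs $A\subset V$ is smooth and irreducible of dimension $\dim\Bun+g-1+d$. Its fibre over $V$ is $Q(V)$, and the lemma follows from generic smoothness.
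\end{proof}

\begin{lemma}\label{pencil}
For a general bundle $E$ of rank $r\geq2$ and degree zero, the locus of $L\in J$ with $h^0(E\otimes L)\geq2$ has codimension at least four.
\end{lemma}

\begin{proof}
The tensor product map $\Bun_{r,0}\times J\to\Bun_{r,r(g-1)}$ is smooth. It therefore suffices to show that the bundles $V\in\Bun_{r,r(g-1)}$ with $h^0(V)\geq2$ have codimension at least four. Note that $\chi(V)=0$. Two independent sections of $V$ generate either a subsheaf $\cO^2$, or a line bundle $N$ with $h^0(N)\geq2$.

In the first case, $\chi(\cO^2,V/\cO^2)=4(g-1)$, and the trivial bundle has codimension $4g$ in $\Bun_{2,0}$. By \eqref{count}, these $V$ have codimension at least four.

In the second case, let $e=\deg N$, so that $e\geq2$. We have $\chi(N,V/N)=g-1-re$. The fibres of $\operatorname{Sym}^eC\to\Pic^e(C)$ over such $N$ have positive dimension, so $N$ moves in a family of dimension at most $e-1$. We may thus take $c\geq g-e+1$ in \eqref{count}. The codimension is at least $(r-1)e+2\geq4$.
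\end{proof}

\begin{lemma}\label{kernel}
Let $E$ be a general bundle of rank $r\geq2$ and degree zero, and let $L$ be a general point of $\Theta_E$. Then a non-zero map $t:E\to K\otimes L^{-1}$ is surjective, and $Q(\ker t)$ is finite.
\end{lemma}

\begin{proof}
The triples $(E,L,[t])$ are the line subsheaves of degree $1-g$ in $E^*$. As in Lemma \ref{smooth}, they form an irreducible stack of dimension $\dim\Bun+g-1$. The two conditions of the lemma are open on this stack.

They hold for any extension of $K\otimes L^{-1}$ by a general bundle $W$ of rank $r-1$ and degree $1-g$. Indeed, $Q(W)$ is finite by Lemma \ref{smooth} if $r\geq3$, and it is one point if $r=2$. So the conditions fail only on a substack of smaller dimension. The fibre of this substack over a general $E$ has dimension less than $g-1$, and it cannot dominate $\Theta_E$.
\end{proof}

\begin{lemma}\label{flags}
Let $g=3$ and $r\geq3$. The scheme $\Sigma_0$ of Section 5 is either empty or smooth and irreducible of dimension $\dim B-1$. The image of $\Sigma\setminus\Sigma_0$ in $B$ has codimension at least two.
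\end{lemma}

\begin{proof}
Let $(E,A,[t])\in\Sigma$. Let $G_1\subset E$ be the saturation of $A$, and let $G_3\subset A\otimes K$ be the image of $t$. The map $t$ kills $G_1$, because its target is torsion free. So $E$ has a filtration by subbundles with quotients $G_1,G_2,G_3$ of ranks $1,r-2,1$. The inclusions $G_3\subset A\otimes K\subset G_1\otimes K$ give
\begin{equation}\label{condition}
G_3\simeq G_1\otimes K(-Z)
\end{equation}
for an effective divisor $Z$, of degree $e$ say. We have $e=0$ exactly on $\Sigma_0$.

Since $\deg G_3-\deg G_1=4-e$, the Riemann--Roch theorem gives
$$\chi(G_1,G_2)+\chi(G_2,G_3)=-(r-2)e,\qquad\chi(G_1,G_3)=2-e.$$
The condition \eqref{condition} has codimension at least $3-e$, with equality for $e=0$. By \eqref{count}, the stack of these filtrations has dimension at most
$$\dim\Bun-1-(r-2)e,$$
with equality for $e=0$. All the conditions are invariant under twisting by $\Pic^0(C)$, so the same count holds with trivial determinant. For $e\geq1$ this proves the second assertion.

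A family of points of $\Sigma_0$ is the same as a family of filtered stable bundles as above with $G_3\simeq G_1\otimes K$ locally on the base. The pairs $(G_1,G_2)$ are subject only to the condition $\det G_2\simeq G_1^{-2}\otimes K^{-1}$. They form a smooth irreducible stack, because $\det:\Bun_{r-2,0}\to\Pic^0(C)$ is smooth with irreducible fibres. The stack of filtered bundles is smooth over it with irreducible fibres, and stability is an open condition. This proves the first assertion.
\end{proof}

\end{document}
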